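\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{ques}{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\dimh}{\dim_H}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}

\title{Hall's ray in the weighted Lagrange spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the weighted Lagrange spectrum of real $m\times n$ matrices contains an interval $[0,c_0]$, for all $m$, $n$ and all weights. This answers, near the origin, a question of Kleinbock. Outside two unweighted cases, we also show that the matrices whose approximation constant equals $c$ form a set of Hausdorff dimension at least $mn-c^{\gamma}$. The proof selects a rational approximation by effective equidistribution, and then finds bounded trajectories inside the hyperplane on which that approximation has the prescribed quality.
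\end{abstract}

\maketitle

\section{Introduction}

Let $m,n\in\N$ and $d=m+n$, and write $M$ for the space of real $m\times n$ matrices. Fix \emph{weights}
\[
a_1\ge\dots\ge a_m>0,\qquad b_1\ge\dots\ge b_n>0,\qquad \sum_i a_i=\sum_j b_j=1,
\]
and for $x\in\R^m$, $y\in\R^n$ put
\[
\|x\|_{\ba}=\max_i|x_i|^{1/a_i},\qquad \|y\|_{\bb}=\max_j|y_j|^{1/b_j}.
\]
The \emph{weighted approximation constant} of $A\in M$ is
\[
\Theta(A):=\liminf_{q\in\Z^n,\ \|q\|_{\bb}\to\infty}\ \|q\|_{\bb}\min_{p\in\Z^m}\|Aq+p\|_{\ba}.
\]
Minkowski's theorem gives $\Theta(A)\le1$, and $\Theta$ vanishes almost everywhere. The \emph{weighted Lagrange spectrum} and its level sets are
\[
\cL_{\ba,\bb}:=\{\Theta(A):A\in M\},\qquad L_{\ba,\bb}(c):=\{A\in M:\Theta(A)=c\}.
\]

For $m=n=1$ this is the classical spectrum, and continued fractions give a detailed picture.
\begin{itemize}
\item Above $1/3$ it is discrete (Markoff \cite{Markoff}).
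\item It contains an interval with left endpoint $0$, known as Hall's ray \cite{Hall}.
\item The dimension of the level set at $c$ tends to $1$ as $c\to0$ (Moreira \cite{Moreira}).
\end{itemize}

\subsection{The weighted Lagrange spectrum}
In higher dimensions, work on the spectrum has concentrated on equal weights, $a_i=1/m$ and $b_j=1/n$. Akhunzhanov and Moshchevitin \cite{AM,Akh} found points of the spectrum of vectors in short intervals near $0$. Ward \cite{Ward} showed, for the Euclidean norm, that much shorter intervals are attained on sets of positive dimension. He also obtained Hall's ray for square matrices and supremum norms, by using diagonal matrices. Kleinbock \cite{Kleinbock} proved that for equal weights the closure of the spectrum is always an interval.

For general weights, much is known about the set $\{\Theta>0\}$. It has full dimension \cite{PV,KW}. For vectors it also meets many lines and manifolds in large sets \cite{BPV,Ber,BNY}. These results do not say which values $\Theta$ takes. Kleinbock's argument does not apply either: it needs $M$ to be the whole expanding horospherical subgroup of the associated flow, and this fails for unequal weights. He therefore raised the following problem.

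\begin{ques}[Kleinbock \cite{Kleinbock}]\label{q}
What is the structure of $\cL_{\ba,\bb}$ for general weights?
\end{ques}

We determine the spectrum in a neighbourhood of the origin.

\begin{theorem}\label{main}
For all $m,n$ and all weights there is $c_0>0$ such that
\[
[0,c_0]\subseteq\cL_{\ba,\bb}.
\]
If
\begin{equation}\label{eq:standing}
m+n\ge3\qquad\text{and}\qquad a_m+b_n\ne1,
\end{equation}
then there is also $\gamma>0$ such that, for all sufficiently small $c>0$,
\[
\dimh L_{\ba,\bb}(c)\ge mn-c^{\gamma}.
\]
\end{theorem}

\begin{remark}
Condition \eqref{eq:standing} excludes only $m=n=1$, and $m=n=2$ with equal weights. In particular it holds for vectors and linear forms in two or more variables, with any weights.
\end{remark}

\begin{remark}
By Kleinbock and Mirzadeh \cite{KMi}, the codimension of $\{\Theta\ge c\}$ is at least a fixed power of $c$ for small $c$. The dimension bound is therefore sharp up to the value of $\gamma$.
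\end{remark}

\begin{remark}
Theorem~\ref{main} does not describe the spectrum above $c_0$. That part of Question~\ref{q} is not settled here, and we do not compute $c_0$.
\end{remark}

The proof is a Cantor construction with two kinds of turn. Regular turns avoid all very good approximations. Sparse exceptional turns insert one approximation $(p,q)$ whose quality is as close to $c$ as we please. This alternation is the scheme of Ward's rapid absolute game \cite{Ward}, whose predecessors are discussed there. We use boxes adapted to the weights, as in \cite{KW}.

The difficulty lies in the unlimited precision. Fixing the quality of $(p,q)$ confines $A$ to an affine hyperplane for an arbitrarily long time, and that hyperplane may be covered by better approximations. We deal with this in two steps. Proposition~\ref{prop:wall} gives a Diophantine condition under which the hyperplane contains a bounded trajectory. Its proof combines quantitative non-divergence with an auxiliary diagonal flow, a method due to Beresnevich \cite{Ber} and Beresnevich, Nesharim and Yang \cite{BNY}. Lemma~\ref{lem:steer} then shows that the construction can be steered, well in advance, to a pair $(p,q)$ whose hyperplane satisfies the condition on as many scales as we need.

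In the last section we show that the same construction prescribes a whole closed set of approximation constants for a single matrix.

\section{A framework with regular and exceptional turns}\label{sec:framework}

Assume \eqref{eq:standing} unless stated otherwise, and put
\[
\kappa:=\min\{a_m,\ b_n,\ |1-a_m-b_n|,\ 1/4\}>0.
\]
Logarithms are to base $2$. We write $|\cdot|$ for the largest absolute value of a coordinate, and $\lambda$ for Lebesgue measure. Implied constants depend only on the weights unless we say otherwise.

\subsection{Cells and moves}
For an integer $t\ge0$, a \emph{cell of level $t$} is a box in $[0,1)^{mn}\subset M$ whose $(i,j)$ side is a half-open dyadic interval of length $2^{-\lfloor(a_i+b_j)t\rfloor}$. The level is regarded as part of the data. The cells of successive levels form nested partitions. A \emph{move of depth $R$} passes from a cell of level $t$ to one of its subcells of level $t+R$.

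\begin{definition}
A non-empty family $\cS$ of cells is \emph{$(\ell,\eta)$-regular} if, from every $Q\in\cS$, a proportion at least $1-\eta$ of the moves of depth $\ell$ end in $\cS$. These are the \emph{regular moves}. An \emph{exceptional rule of depth $R\ge1$} is a map $Y:\cS\to\cS$ such that $Q\to Y(Q)$ is always a move of depth $R$.

Given exceptional rules $Y_1,Y_2,\dots$, a \emph{play} is an infinite sequence of moves within $\cS$ in which each $Y_k$ is applied exactly once, in order, and all other moves are regular. Its \emph{outcome} is the point common to the closures of its cells.
\end{definition}

\begin{theorem}\label{thm:dim}
Let $\cS$ be $(\ell,\eta)$-regular with $0<\eta\le1/2$. For any sequence of exceptional rules, the set of outcomes has Hausdorff dimension at least $mn-3\eta/\kappa$.
\end{theorem}

\subsection{Proof of Theorem~\ref{main}}
Define
\[
g_t=\diag(2^{a_1t},\dots,2^{a_mt},2^{-b_1t},\dots,2^{-b_nt}),\qquad
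u_A=\begin{pmatrix}I_m&A\\0&I_n\end{pmatrix},
\]
and $\Pi(x,y)=\|x\|_{\ba}\|y\|_{\bb}$. Then $\Pi$ is $g_t$-invariant, and $\Theta(A)$ is the lower limit of $\Pi(u_Aw)$ over $w=(p,q)\in\Z^d$ as $|q|\to\infty$.

Fix $c>0$ and $z\in\Z^d$. A move $Q\to Q'$ from level $t$ to level $t'$ is \emph{clear apart from $z$} if
\[
|g_su_Aw|>c^{\kappa/3}\qquad\text{for all }A\in\overline{Q'},\ \text{all real }s\in[t,t'],\ \text{and all }w\in\Z^d\setminus\Z z.
\]
It is \emph{clear} if this holds with $z=0$. Most of the paper is devoted to the following statement.

\begin{theorem}\label{thm:moves}
There is $\gamma_1>0$ such that for every sufficiently small $c>0$ there exist $\ell\in\N$ and an $(\ell,c^{\gamma_1})$-regular family $\cS$ with the following properties.
\begin{enumerate}
\item Every regular move is clear.
\item For each $\theta\in[c,c^{3/4}]$ and $\varepsilon>0$ there is an exceptional rule $Y$ as follows. For every $Q\in\cS$, of level $t$ say, there is a primitive $z=(p,q)\in\Z^d$ with $|q|\ge2^{\kappa t}$ such that $Q\to Y(Q)$ is clear apart from $z$, and
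\[
|\Pi(u_Az)-\theta|<\varepsilon\qquad\text{for all }A\in\overline{Y(Q)}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main} via Theorems~\ref{thm:dim} and~\ref{thm:moves}]
Let $Y_k$ be the rule for $\theta=c$ and $\varepsilon=c/(2k)$. Let $A$ be the outcome of a play, and let $z_k=(p_k,q_k)$ be the vector attached to its $k$th exceptional turn. Then $|q_k|\to\infty$, $\Pi(u_Az_k)\ge c/2$ and $\Pi(u_Az_k)\to c$. Hence $\Theta(A)\le c$.

Suppose that $w=(p,q)\in\Z^d$ has $\Pi(u_Aw)\le c^{2/3}$ and that $|q|$ is large. Define $s$ by $2^{-s}\|q\|_{\bb}=c^{1/3}$. Both components of $g_su_Aw$ have quasi-norm at most $c^{1/3}$, so $|g_su_Aw|\le c^{\kappa/3}$. The time $s$ belongs to some move of the play. Therefore
\begin{equation}\label{eq:only}
w\in\Z z_k\quad\text{for some }k.
\end{equation}
Since $\Pi(jv)\ge j^2\Pi(v)$ for $j\in\Z$, each $k$ accounts for only finitely many such $w$, and these satisfy $\Pi(u_Aw)\ge\Pi(u_Az_k)$. Thus $\Theta(A)=c$.

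Theorem~\ref{thm:dim} now gives the dimension bound with $\gamma=\gamma_1/2$. In particular $L_{\ba,\bb}(c)\neq\emptyset$ for all small $c>0$, and $\Theta(0)=0$.

In the two cases excluded by \eqref{eq:standing} the interval is already known. For $m=n=1$ it is Hall's theorem \cite{Hall}. For $m=n=2$ with equal weights it is \cite[Theorem~7.1]{Ward}: in our normalisation, $\Theta(\diag(x,x))$ is the square of the classical constant of $x$.
\end{proof}

\section{Preliminaries for Theorem~\ref{thm:dim}}

We need one standard fact about Hausdorff dimension; see \cite[Chapter~4]{Falconer}.

\begin{lemma}[Mass distribution principle]\label{lem:mdp}
Let $\nu$ be a Borel probability measure carried by a compact set $F\subset M$. If there is $C$ such that every ball of small radius $r$ has $\nu$-measure at most $Cr^s$, then $\dimh F\ge s$.
\end{lemma}

We also record two properties of cells. A cell of level $t$ has sides at most $2^{1-\kappa t}$. Since $\sum_{i,j}(a_i+b_j)=d$, a move of depth $R$ divides the volume by at most $2^{dR+mn}$.

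\section{Proof of Theorem~\ref{thm:dim}}

Fix an initial cell in $\cS$, on which the constants in this section may depend. Let $R_k$ be the depth of $Y_k$. Once $Y_1,\dots,Y_{k-1}$ have been used, apply $Y_k$ as soon as the current level $t$ satisfies
\[
\eta t\ge\sum_{j\le k}(dR_j+mn).
\]
At every other turn choose a regular move uniformly at random. The sequence of levels is deterministic. Let $\nu$ be the law of the outcome.

Let $t$ be large, and consider the turns that begin at a level below $t$. At most $t$ of them are regular. Each of these multiplies the ratio of the probability of the current cell to its volume by at most $(1-\eta)^{-1}\le2^{2\eta}$. The exceptional turns together multiply this ratio by at most $2^{\eta t}$. So the probability that the play eventually lies in a given cell $Q$ of level $t$ is $\ll2^{3\eta t}\lambda(Q)$.

Given a ball of small radius $r$, take $t=\lceil\kappa^{-1}\log(1/r)\rceil$. The cells of level $t$ whose closures meet the ball have total volume $\ll r^{mn}$. The ball therefore has $\nu$-measure $\ll r^{mn-3\eta/\kappa}$, and Lemma~\ref{lem:mdp} completes the proof. \qed

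\section{Preliminaries for the proof of Theorem~\ref{thm:moves}}

Let $X$ be the space of unimodular lattices in $\R^d$, with its invariant probability measure $\mu$. Put $\sys(\Lambda)=\min\{|w|:0\ne w\in\Lambda\}$, so that $\sys(\Lambda)\le1$. The sets $\{\sys\ge\delta\}$ are compact by Mahler's criterion.

Denote the standard basis of $\R^m\times\R^n$ by $e_1,\dots,e_m,f_1,\dots,f_n$. A \emph{multivector of $\Lambda$} is a non-zero product $\Gamma=w_1\wedge\dots\wedge w_k$ with $w_i\in\Lambda$ and $0<k<d$. Minkowski's theorem gives
\begin{equation}\label{eq:mink}
|\Gamma|\gg\sys(\Lambda)^k\ge\sys(\Lambda)^d.
\end{equation}

Define $\Phi_t:M\to M$ by $(\Phi_tB)_{ij}=2^{(a_i+b_j)t}B_{ij}$, so that
\[
g_tu_B=u_{\Phi_tB}\,g_t.
\]
If $Q$ is a cell of level $t$ with centre $A_Q$, then $\Phi_t(Q-A_Q)$ is a box centred at $0$ with sides in $[1,2]$. The matrices $u_B^{\pm1}$ multiply the norm of a vector by at most $1+n|B|$. Finally, let
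\[
M':=\{B\in M:B_{mn}=0\}.
\]
Cells in $M'$ are defined as in $M$, omitting the coordinate $(m,n)$.

\subsection{Three results on the space of lattices}
The first is the quantitative non-divergence estimate of Kleinbock and Margulis \cite[Theorem~5.2]{KM98}, in the case of polynomial maps.

\begin{lemma}\label{lem:KM}
There is $\alpha>0$ with the following property. Let $\Omega$ be a box with sides in $[1,2]$, in $M$ or in $M'$. Let $h\in\SL_d(\R)$, $\Lambda\in X$ and $0<\rho\le1$. Suppose that $\sup_{B\in\Omega}|hu_B\Gamma|\ge\rho$ for every multivector $\Gamma$ of $\Lambda$. Then for all $r>0$,
\[
\lambda\{B\in\Omega:\sys(hu_B\Lambda)<r\}\ll(r/\rho)^\alpha.
\]
\end{lemma}

The second is their effective equidistribution theorem \cite[Theorem~1.3]{KM12}. The dependence on the test function is made explicit in \cite{KMi}. Here $\|\psi\|_{C^k}$ is the largest supremum norm of a derivative of $\psi$ of order at most $k$ along a fixed basis of the Lie algebra.

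\begin{lemma}\label{lem:equi}
There are $k\in\N$ and $\chi>0$ such that, for every compact $K\subset X$ and $f\in C_c^\infty(M)$,
\[
\left|\int_M f(B)\psi(g_tu_B\Lambda)\,dB-\int_M f\,d\lambda\int_X\psi\,d\mu\right|\ll_{f,K}\|\psi\|_{C^k}\,2^{-\chi t}
\]
for all $\Lambda\in K$, $t\ge0$ and $\psi\in C_c^\infty(X)$.
\end{lemma}

We use it only as an upper bound. Let $G_r$ be the set of $g\in\SL_d(\R)$ for which $g-I$ has operator norm at most $r$. There is $C_0$ such that, for every relatively compact Borel set $\cE\subset X$, every $\Lambda\in K$ and $0<r<1/2$,
\begin{equation}\label{eq:equi}
\lambda\{B\in M:|B|\le1,\ g_tu_B\Lambda\in\cE\}\ll_K\mu(G_r\cE)+r
\qquad\text{if }t\ge C_0\log(1/r).
\end{equation}
Indeed, convolve the indicator of $G_{r/4}\cE$ with a smooth probability density supported in $G_{r/8}$. This gives $\psi$ with $1_{\cE}\le\psi\le1_{G_r\cE}$ and $\|\psi\|_{C^k}\le r^{-O(1)}$. Now apply Lemma~\ref{lem:equi} with a fixed $f\ge0$ equal to $1$ on $\{|B|\le1\}$.

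The third is a case of Rogers' mean value formula \cite{Rogers}.

\begin{lemma}\label{lem:rogers}
If $d\ge3$ and $F:\R^d\times\R^d\to[0,\infty)$ is Borel, then
\[
\int_X\ \sum_{\substack{v,w\in\Lambda\\ \text{linearly independent}}}F(v,w)\,d\mu(\Lambda)=\iint F(v,w)\,dv\,dw.
\]
\end{lemma}

\subsection{Expansion of multivectors}
When $m=1$ or $n=1$, the matrices $u_B$ with $B\in M'$ fix a multivector that $g_t$ contracts. An auxiliary flow detects lattices having a multivector close to that direction. Put
\[
D_s=\begin{cases}
2^{-s/d}\diag(1,\dots,1,2^s,1)&\text{if }n=1,\\
2^{s/d}\diag(1,\dots,1,2^{-s})&\text{if }m=1,\\
I&\text{if }m,n\ge2.
\end{cases}
\]
The matrix $D_s$ commutes with $g_t$, and with $u_B$ for $B\in M'$. For $s\ge0$ it does not shrink $e_m$, and $|D_s\Gamma|\ge2^{-s}|\Gamma|$ for every multivector $\Gamma$. Define
\[
\sigma(\Lambda):=\inf_{s\in\Z_{\ge0}}2^{s/(6d)}\sys(D_s\Lambda).
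\]

\begin{lemma}\label{lem:expand}
For every multivector $\Gamma$ of $\Lambda\in X$ and every $t\ge0$,
\begin{align}
\sup_{B\in M,\ |B|\le1/2}|g_tu_B\Gamma|&\gg2^{\kappa t}\sys(\Lambda)^d,\label{eq:exp1}\\
\sup_{B\in M',\ |B|\le1/2}|g_tu_B\Gamma|&\gg2^{\kappa t}\sigma(\Lambda)^d.\label{eq:exp2}
\end{align}
\end{lemma}

\begin{proof}
Let $\Gamma$ have degree $k$, and write $\Gamma=\sum\Gamma_{I,J}\,e_I\wedge f_J$. The coordinate of $u_B\Gamma$ along $e_I\wedge f_J$ is
\begin{equation}\label{eq:minors}
\sum\pm\,\Gamma_{I\setminus I',\,J\cup J'}\det B_{I',J'},
\end{equation}
summed over $I'\subseteq I$ and $J'$ disjoint from $J$ with $|I'|=|J'|$. Distinct minors have no monomial in common, and the only minor vanishing identically on $M'$ is the entry $B_{mn}$. So the supremum of the absolute value of \eqref{eq:minors} controls every coordinate of $\Gamma$ that occurs in it with a minor which is not identically zero.

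Fix a coordinate $\Gamma_{I_0,J_0}$. We choose an expression \eqref{eq:minors} containing it.
\begin{itemize}
\item If $k<m$, take $J=\emptyset$ and $J'=J_0$. Take $I'$ of size $|J_0|$ disjoint from $I_0\cup\{m\}$, and $I=I_0\cup I'$. Then $g_t$ expands $e_I$ by at least $2^{a_mt}$.
\item If $k>m$, take $I=\{1,\dots,m\}$, and take $J\subseteq J_0$ of size $k-m$, containing $n$ if $n\in J_0$. As $|J|<n$, the flow expands $e_I\wedge f_J$ by at least $2^{b_nt}$.
\item If $k=m$, take $I=\{1,\dots,m\}$ and $J=\emptyset$. The expansion factor is $2^t$.
\end{itemize}
Together with \eqref{eq:mink} this proves \eqref{eq:exp1}. It also proves \eqref{eq:exp2} for $k\ne m$, since the minor is then not $B_{mn}$.

Let $k=m$. The only coordinate lost on $M'$ is the one along $e_1\wedge\dots\wedge e_{m-1}\wedge f_n$. Let $H=|\Gamma|$, and let $\rho$ be the largest absolute value of the other coordinates. Using $B=0$ for the lost coordinate, we find that the left side of \eqref{eq:exp2} is
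\begin{equation}\label{eq:two}
\gg\max\{2^{(1-a_m-b_n)t}H,\ 2^t\rho\}.
\end{equation}
If $m,n\ge2$, then $1-a_m-b_n\ge\kappa$ and we are done.

Otherwise $1-a_m-b_n\ge-1/2$, so \eqref{eq:two} is at least $2^{t/4}\sqrt{H\rho}$. We may assume $\sigma(\Lambda)>0$. By \eqref{eq:mink} and the definition of $D_s$, every integer $s\ge0$ satisfies
\[
\sigma(\Lambda)^d2^{-s/6}\ll|D_s\Gamma|\le2^{s/d}\max\{2^{-s}H,\rho\}.
\]
As $1/d+1/6\le1/2$, this gives $\sigma(\Lambda)^d\ll\max\{2^{-s/2}H,2^{s/2}\rho\}$. Hence $\rho>0$, and the choice $s=\lfloor\log(H/\rho)\rfloor$ yields $\sqrt{H\rho}\gg\sigma(\Lambda)^d$.
\end{proof}

\subsection{Bounded trajectories in a hyperplane}
From now on let
\[
\beta:=\frac{\kappa^2}{180\,d^2}.
\]

\begin{proposition}\label{prop:wall}
Let $\delta>0$ be sufficiently small, and suppose that $\Lambda\in X$ satisfies
\begin{equation}\label{eq:dio}
\sys(D_sg_t\Lambda)\ge\delta\,2^{-\beta(s+t)}
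\end{equation}
for all integers $s,t\ge0$. Then there is $B\in M'$ with $|B|\le1$ such that $\sys(g_tu_B\Lambda)\ge\delta^{4d}$ for all integers $t\ge0$.
\end{proposition}

\begin{proof}
For integers $s\ge0$ put
\[
r_s=\delta^{4d}2^{-s/(6d)},\qquad \ell_s=\lceil6d\kappa^{-1}\log(1/r_s)\rceil.
\]
Then
\begin{equation}\label{eq:ells}
\kappa\ell_s\ge s+6d\log(1/r_0),\qquad s+\ell_s\le9d\kappa^{-1}\log(1/r_s).
\end{equation}
Let $F_{t,s}$ be the union of the cells of level $t$ in $M'$ that contain a point $B$ with $\sys(D_sg_tu_B\Lambda)<r_s$. Because $D_s$ commutes with $u_{B'}$ for all $B'\in M'$, every $B\in F_{t,s}$ satisfies $\sys(D_sg_tu_B\Lambda)<(1+2n)r_s$.

Let $S_t$ be the unit cube of $M'$ with all $F_{t',s}$, $0\le t'\le t$, $s\ge0$, removed. For $t<0$ it is the whole cube. We claim that for all $s,t\ge0$,
\begin{equation}\label{eq:lookback}
\lambda(F_{t,s}\cap S_{t-\ell_s})\ll r_s^{\alpha/2}\lambda(S_{t-\ell_s}).
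\end{equation}

Suppose first that $t\ge\ell_s$. Let $B_0$ be the centre of a cell of level $t-\ell_s$ in $S_{t-\ell_s}$. The lattice $\Lambda_0=g_{t-\ell_s}u_{B_0}\Lambda$ has $\sigma(\Lambda_0)\ge r_0$. By \eqref{eq:exp2} and \eqref{eq:ells}, each multivector $\Gamma$ of $\Lambda_0$ satisfies
\[
\sup_{B\in M',\ |B|\le1/2}|D_sg_{\ell_s}u_B\Gamma|\gg2^{\kappa\ell_s-s}r_0^d\ge r_0^{-5d}.
\]
For small $\delta$ we may therefore apply Lemma~\ref{lem:KM} with $\rho=1$. It shows that $F_{t,s}$ occupies a proportion $\ll r_s^\alpha$ of the cell.

Suppose next that $t<\ell_s$. By \eqref{eq:mink}, \eqref{eq:dio} and \eqref{eq:ells}, each multivector $\Gamma$ of $\Lambda$ satisfies
\[
|D_sg_t\Gamma|\gg\delta^d2^{-d\beta(s+\ell_s)}\ge r_s^{1/4+9d^2\beta/\kappa}\ge r_s^{1/2}.
\]
Lemma~\ref{lem:KM} on the unit cube gives $\lambda(F_{t,s})\ll r_s^{\alpha/2}$. This proves \eqref{eq:lookback}.

We finish with the local lemma argument of Peres and Schlag \cite{PS}. Put $\xi=\alpha\kappa/(36d)$, so that $2^{\xi\ell_s}\le r_s^{-\alpha/4}$. We show by induction that $\lambda(S_t)\ge2^{-\xi}\lambda(S_{t-1})$. This is trivial for $t<0$. If it holds at all earlier times, then \eqref{eq:lookback} gives
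\[
\lambda(S_{t-1}\setminus S_t)\le\sum_{s\ge0}\lambda(F_{t,s}\cap S_{t-\ell_s})
\ll\sum_{s\ge0}r_s^{\alpha/2}2^{\xi\ell_s}\lambda(S_{t-1})
\ll r_0^{\alpha/4}\lambda(S_{t-1}).
\]
For small $\delta$ the left side is thus at most $(1-2^{-\xi})\lambda(S_{t-1})$, as required. Every $S_t$ is non-empty, and any point common to their closures has the stated property.
\end{proof}

\begin{corollary}\label{cor:wall}
Let $\delta>0$ be sufficiently small. For each $L\in\N$ there is $H\in\N$ with the following property. If $\Lambda$ satisfies \eqref{eq:dio} whenever $s+t\le H$, then some $B\in M'$ with $|B|\le1$ has
\[
\sys(g_tu_B\Lambda)>\tfrac12\delta^{4d}\qquad(t=0,1,\dots,L).
\]
\end{corollary}

\begin{proof}
The lattices satisfying the conclusion form an open set. Those satisfying the hypothesis form compact sets that decrease with $H$. By Proposition~\ref{prop:wall} their intersection lies in the open set, so one of them does.
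\end{proof}

\section{Proof of Theorem~\ref{thm:moves}}

Set
\[
T=\lceil2\log(1/c)\rceil,\qquad \delta=2^{-\beta T},\qquad \zeta=\delta^{5d},\qquad \ell=\lceil2d\kappa^{-1}\log(1/\zeta)\rceil.
\]
Throughout, ``$c$ is small'' refers to a bound depending only on the weights. In particular the bound does not depend on $\theta$ or $\varepsilon$. We have $c^{3\beta}\le\delta\le c^{2\beta}$ and
\begin{equation}\label{eq:margin}
2^{-\ell}\zeta\ge\zeta^{3d/\kappa}\ge c^{45d^2\beta/\kappa}=c^{\kappa/4}.
\end{equation}
For a cell $Q$ of level $t$ put $\Lambda_Q=g_tu_{A_Q}\Z^d$. If $A\in\overline Q$, then $g_tu_A\Z^d=u_B\Lambda_Q$ for some $B$ with $|B|\le1$. Define
\[
\cS:=\{Q:\sys(\Lambda_Q)\ge\zeta\}.
\]
This family contains the cell of level $0$.

\subsection{Regular turns}
Let $Q\in\cS$ have level $t$. For $A\in\overline Q$ and $t\le s\le t+\ell$, inequality \eqref{eq:margin} gives
\[
\sys(g_su_A\Z^d)\ge\frac{2^{-\ell}\zeta}{1+n}>c^{\kappa/3}.
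\]
So every move of depth $\ell$ from $Q$ is clear.

Since $2^{\kappa\ell}\zeta^d\ge\zeta^{-d}$, estimate \eqref{eq:exp1} allows us to apply Lemma~\ref{lem:KM} to $\Lambda_Q$ with $h=g_\ell$ and $\rho=1$. Hence there is $C_1$ such that, for every $r>0$, the proportion of moves $Q\to Q'$ of depth $\ell$ with $\sys(\Lambda_{Q'})<r$ is at most $C_1r^\alpha$. Taking $r=\zeta$ shows that $\cS$ is $(\ell,c^{\gamma_1})$-regular with $\gamma_1=\alpha\beta$. This proves (1).

Fix $\delta_0\in(0,1)$ with $C_1\delta_0^\alpha\le1/2$, and call $Q$ \emph{thick} if $\sys(\Lambda_Q)\ge\delta_0$. Thick cells belong to $\cS$ when $c$ is small. From any cell of $\cS$, at least half of the moves of depth $\ell$ end in a thick cell.

\subsection{Exceptional turns}
Fix $\theta\in[c,c^{3/4}]$ and $\varepsilon>0$.

\subsubsection{Selecting an approximation}
Put $\delta_1=\delta_0/(1+n)$. Choose $R_0$ so that every lattice with $\sys\ge\delta_1$ has a point within distance $R_0$ of each point of $\R^d$. Let $V$ be the set of $(x,y)\in\R^m\times\R^n$ such that $\delta_1\le y_n\le11R_0$ and all other coordinates have absolute value at most $y_n/8$. Define $V^+$ in the same way, with the bounds $\delta_1/2$, $22R_0$ and $y_n/4$.

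Every lattice with $\sys\ge\delta_1$ has a primitive vector in $V$. To find one, take a lattice point within $R_0$ of $10R_0f_n$ and pass to the primitive vector on its ray.

For $v=(x,y)\in V^+$ let
\[
\tau_v=(\theta/\|y\|_{\bb})^{a_m}.
\]
Let $B_v\in M$ have last column $(\tau_ve_m-x)/y_n$ and all other columns zero. Then
\[
u_{B_v}v=(\tau_ve_m,y),\qquad \Pi(u_{B_v}v)=\theta.
\]
Let $N_v\in\SL_n(\R)$ be the map that subtracts $y_j/y_n$ times the last coordinate from the $j$th coordinate, for each $j<n$. Put
\[
n_v=\diag(I_m,N_v),\qquad h_v=n_vu_{B_v},
\]
so that $h_vv=\tau_ve_m+y_nf_n$. The maps $v\mapsto h_v^{\pm1}$ are bounded and Lipschitz on $V^+$, uniformly in $\theta\le1$.

For an integer $j\ge T$, let $\cE_j$ be the set of lattices with $\sys\ge\delta_1$ that contain linearly independent vectors $v\in V$ and $w$ with
\[
|D_sg_th_vw|<2^{-\beta j}\quad\text{for some integers }s,t\ge0,\ s+t\le j.
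\]

\begin{lemma}\label{lem:rare}
Put $C_2=3C_0$. Let $Q$ be a thick cell of level $t_0$, let $j\ge T$, and let $t'\ge C_2j$. Then the proportion of $A\in Q$ with $g_{t_0+t'}u_A\Z^d\in\cE_j$ is $\ll2^{-\beta j}$.
\end{lemma}

\begin{proof}
Put $r=2^{-3j}$. Let $v,w,s,t$ witness that a lattice lies in $\cE_j$, and let $g\in G_r$. For small $c$ we have $gv\in V^+$ and $h_{gv}gh_v^{-1}=I+O(r)$. Conjugation by $D_sg_t$ multiplies matrix entries by at most $2^{s+2t}\le2^{2j}$. Therefore
\[
|D_sg_th_{gv}\,gw|<2^{1-\beta j}.
\]
Each matrix $D_sg_th_{v'}$ has determinant one. Applying Lemma~\ref{lem:rogers} for each pair $(s,t)$, we obtain
\[
\mu(G_r\cE_j)\le(j+1)^2\lambda(V^+)\bigl(2^{2-\beta j}\bigr)^d\ll2^{-\beta j}.
\]
The claim follows from \eqref{eq:equi} with $K=\{\sys\ge\delta_0\}$.
\end{proof}

\begin{lemma}\label{lem:steer}
Let $c$ be small. Let $J\ge T$ be any integer, and put $N=\lceil C_2J/\ell\rceil+1$. From every $Q\in\cS$ there are regular moves $Q=Q_0\to Q_1\to\dots\to Q_N$ through thick cells $Q_1,\dots,Q_N$, and a point $A_1\in Q_N$, such that
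\begin{equation}\label{eq:steer}
|\Phi_{t_1}(A_1-A_{Q_N})|\le\tfrac18,\qquad g_{t_1}u_{A_1}\Z^d\notin\bigcup_{T\le j\le J}\cE_j,
\end{equation}
where $t_1$ is the level of $Q_N$.
\end{lemma}

\begin{proof}
Choose each $Q_i$ uniformly among the thick cells reached from $Q_{i-1}$ by a move of depth $\ell$. Then choose $A_1$ uniformly in $Q_N$. The first condition in \eqref{eq:steer} holds with probability at least $8^{-mn}$.

Fix $j\in[T,J]$ and let $k=\lceil C_2j/\ell\rceil\le N-1$. Conditionally on the thick cell $Q_{N-k}$, the law of $A_1$ has density at most $2^k$ with respect to the uniform measure on that cell. By Lemma~\ref{lem:rare}, the probability that $g_{t_1}u_{A_1}\Z^d\in\cE_j$ is
\[
\ll2^{C_2j/\ell-\beta j}\le2^{-\beta j/2},
\]
because $\ell\ge2C_2/\beta$ for small $c$. The sum over $j\ge T$ is $\ll\delta^{1/2}$, uniformly in $J$. For small $c$ it is less than $8^{-mn}$, so both conditions hold with positive probability.
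\end{proof}

\subsubsection{Moving inside the hyperplane}
Let $L$ be a large integer, to be fixed at the end. Take $H$ from Corollary~\ref{cor:wall}, and apply Lemma~\ref{lem:steer} to $Q\in\cS$ with $J=H+T$.

The lattice $\Lambda=g_{t_1}u_{A_1}\Z^d$ has $\sys(\Lambda)\ge\delta_1$. It therefore contains a primitive vector
\[
v=(x,y)=g_{t_1}u_{A_1}z\in V,\qquad z=(p,q)\in\Z^d.
\]
If $Q$ has level $t_0$, then $|q|\ge\delta_12^{\kappa(t_0+\ell)}\ge2^{\kappa t_0}$. By \eqref{eq:steer}, all integers $s,t\ge0$ with $s+t\le J$ satisfy
\begin{equation}\label{eq:others}
|D_sg_th_vw|\ge2^{-\beta\max\{s+t,\,T\}}\qquad(w\in\Lambda\setminus\Z v).
\end{equation}
For $t\ge T$, the $e_m$-coordinate of $D_sg_th_vv$ is at least $(2^T\theta/\|y\|_{\bb})^{a_m}\ge1$. Hence the lattice $\Lambda'=g_Th_v\Lambda$ satisfies \eqref{eq:dio} for $s+t\le H$. Corollary~\ref{cor:wall} provides $B\in M'$ with $|B|\le1$ and
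\begin{equation}\label{eq:onwall}
\sys(g_tu_B\Lambda')>\tfrac12\delta^{4d}\qquad(t=0,1,\dots,L).
\end{equation}
Put
\[
B^*=B_v+(\Phi_{-T}B)N_v,\qquad A_2=A_1+\Phi_{-t_1}B^*.
\]
For small $c$ we have $|B^*|\le\frac18+\tau_v/\delta_1+O(2^{-\kappa T})<\frac14$. With \eqref{eq:steer} this shows that $A_2\in Q_N$.

The trajectory of $A_2$ after time $t_1$ is $g_{t_1+t}u_{A_2}\Z^d=g_tu_{B^*}\Lambda$. The identity $n_vu_{CN_v}=u_Cn_v$, valid for all $C\in M$, gives
\[
(g_tn_vg_{-t})\,g_tu_{B^*}=u_{\Phi_{t-T}B}\,g_th_v=g_{t-T}u_B\,g_Th_v.
\]
Since $b_n$ is the smallest of the $b_j$, the matrices $(g_tn_vg_{-t})^{\pm1}$ are bounded for $t\ge0$. We use \eqref{eq:others} with the middle expression and \eqref{eq:onwall} with the last one. Passing from integer to real times costs a factor of at most $2$, and we obtain
\begin{align}
|g_tu_{B^*}w|&\gg\delta&&(0\le t\le T,\ w\in\Lambda\setminus\Z v),\label{eq:early}\\
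\sys(g_tu_{B^*}\Lambda)&\gg\delta^{4d}&&(T\le t\le T+L).\label{eq:late}
\end{align}
The implied constants do not depend on $L$.

\subsubsection{Returning to regular play}
Let $Q'$ be the cell of level $t_1+T+L$ containing $A_2$. For $A\in\overline{Q'}$ and $s\le t_1+T+L$ we have $g_su_A=u_Eg_su_{A_2}$ with $|E|\le2$. Now $\delta^{4d}=\zeta/\delta$, and $\zeta\ge c^{\kappa/4}$. So for small $c$, \eqref{eq:early} and \eqref{eq:late} show that $Q'\in\cS$ and that the move $Q_N\to Q'$ is clear apart from $z$. The moves from $Q$ to $Q_N$ are clear. Thus $Y(Q):=Q'$ defines an exceptional rule of depth $N\ell+T+L$, and $Q\to Y(Q)$ is clear apart from $z$.

\subsection{The quality of the inserted approximation}
Let $A\in\overline{Q'}$. Then $g_{t_1}u_Az=(x',y)$, where
\[
x'=\tau_ve_m+(\Phi_{-T}B)N_vy+(\Phi_{-T-L}E)y,\qquad|E|\le2.
\]
The middle term is $y_n$ times the last column of $\Phi_{-T}B$. Its $m$th coordinate vanishes because $B\in M'$. Hence
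\[
x'_m=\tau_v+O(2^{-\kappa L}),\qquad |x'_i|\ll2^{-a_iT}\le c^{2a_i}\quad(i<m).
\]
For $i<m$ we get $|x'_i|^{1/a_i}\|y\|_{\bb}\ll c^2$, which is less than $\theta/2$ for small $c$. On the other hand, $|x'_m|^{1/a_m}\|y\|_{\bb}\to\theta$ as $L\to\infty$, uniformly in $v\in V$ and $A\in\overline{Q'}$. So for $L$ large enough, independently of $Q$,
\[
|\Pi(u_Az)-\theta|<\varepsilon.
\]
This proves (2), and with it Theorem~\ref{thm:moves}. \qed

\section{Further remarks}

The constant $\Theta(A)$ records only the smallest limiting quality of approximation. Let $\mathcal A(A)$ be the set of all limits of sequences $\Pi(u_Aw_k)$, where $w_k=(p_k,q_k)\in\Z^d$ is primitive and $|q_k|\to\infty$. As the target $\theta$ may change from one exceptional turn to the next, we can prescribe the bottom of this set.

\begin{theorem}
Assume \eqref{eq:standing}, and let $c>0$ be sufficiently small. For every non-empty closed set $F\subseteq[c,c^{3/4}]$,
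\[
\dimh\{A\in M:\mathcal A(A)\cap[0,c^{2/3})=F\}\ge mn-c^{\gamma}.
\]
\end{theorem}

\begin{proof}
Choose a sequence $\theta_k\in F$ whose set of limit points is $F$. Let $Y_k$ be the rule of Theorem~\ref{thm:moves} for $\theta_k$ and $\varepsilon=c/(2k)$. For any outcome $A$ we have $\Pi(u_Az_k)-\theta_k\to0$. By the argument leading to \eqref{eq:only}, the only primitive vectors $w=(p,q)$ with $|q|$ large and $\Pi(u_Aw)\le c^{2/3}$ are among the $\pm z_k$. So $\mathcal A(A)\cap[0,c^{2/3})=F$, and Theorem~\ref{thm:dim} gives the bound.
\end{proof}

\end{document}
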